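# Three-manifolds bound four-manifolds with polylogarithmic overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed oriented 3-manifold with $n$ tetrahedra bounds a 4-manifold of bounded geometry with $O(n(\log n/\log\log n)^3)$ simplices. With $O(n\log^3 n)$ simplices, the 4-manifold can be taken simply connected and spin. We deduce that shadow complexity agrees with the Gromov norm up to a polylogarithmic factor. We also construct null-bordisms with polylogarithmic overhead in every dimension.

## 1. Introduction

Let $G_3(n)$ be the least number such that every closed oriented 3-manifold with a $\Delta$-triangulation by at most $n$ tetrahedra bounds an oriented PL 4-manifold with at most $G_3(n)$ 4-simplices. The *degree* of a complex is the largest number of cells containing one vertex. Bounded geometry means bounded degree.

### Previous results

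Costantino and Thurston [CT] proved $G_3(n)=O(n^2)$, with bounded geometry. They obtained $O(n^2)$ for simply connected fillings and $O(n^4)$ for spin fillings. For the shadow complexity $\operatorname{sc}(M)$ and the Gromov norm $\|M\|$, they proved
$$c\|M\|\le \operatorname{sc}(M)\le C\|M\|^2.$$
I know of no later improvement of this last upper bound.

Gromov [Gr] suggested that null-bordisms of linear size exist in every dimension. Chambers, Dotterrer, Manin and Weinberger [CDMW] proved a polynomial bound, improved in the appendix by Manin and Weinberger to $O_\varepsilon(n^{1+\varepsilon})$ for every $\varepsilon>0$. That method also applies to spin bordism. Manin and Weinberger [MW] proved the PL analogue and deduced
$$G_3(n)=O_\varepsilon(n^{1+\varepsilon}),$$
with inexplicit dependence on $\varepsilon$. These are the best previous bounds; see the recent account in [L]. The linear bounds in [L] concern bordisms over a group to a manifold with trivial classifying map, not null-bordisms.

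Separately, Berdnikov [B] embedded bounded-degree $d$-complexes of size $n$ in contractible bounded-degree complexes of size $O(n\log^d n)$. These "parsimonious cones" are not null-bordisms.

### New results

**Theorem A.** There is a universal constant $C$ with the following property. Every closed oriented 3-manifold with a $\Delta$-triangulation by at most $n$ tetrahedra, $n\ge16$, bounds a compact oriented PL 4-manifold with a triangulation of degree at most $C$ and with at most
$$C\,n\left(\frac{\log n}{\log\log n}\right)^3$$
simplices.

This is asymptotically smaller even than Berdnikov's bound for a cone on the manifold.

**Theorem B.** Consider smooth or PL manifolds, oriented or unoriented, or smooth spin manifolds. Put $e=d$ in the unoriented cases and $e=d+\lfloor d/4\rfloor$ otherwise. Let $M$ be a null-bordant closed $d$-manifold with a simplicial triangulation of degree at most $D$ and with $n\ge2$ top simplices. Then $M$ has a null-bordism with a triangulation of degree at most $C(d,D)$ and with at most $C(d,D)\,n\log^e n$ simplices. If $e$ is replaced by $\max(e,d+1)$, this triangulation can be chosen to extend the given one.

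**Theorem C.** Every closed connected spin 3-manifold with $n\ge2$ tetrahedra is the spin boundary of a simply connected 4-manifold with a triangulation of universally bounded degree and $O(n\log^3n)$ simplices.

**Theorem D.** Every compact connected oriented 3-manifold with empty or toral boundary satisfies
$$\operatorname{sc}(M)\le C\,\|M\|\log^3(2+\|M\|).$$

Whether linear bounds hold remains open.

### Method and credits

In §3 we map the cone on $M$ randomly into a product of $k$-ary trees. For $k=2$ the image is a variant of Berdnikov's cone. The essential addition is that the fundamental chain of the cone undergoes square-root cancellation. In §4 we spread out its remaining multiplicities. In §5 we turn chains into bordisms by skeletal induction, a method of Conner and Floyd [CF] used quantitatively by Cha [Ch].

For Theorem A we let $k$ grow with $n$. This gives a smaller filling whose singularities have unbounded size but few isomorphism types. We cancel almost all of them by averaging (§6). This step is inspired by Gaifullin's work on prescribed links [Ga] and by the "Four Russians" device from the theory of algorithms.

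## 2. Preliminaries

We write $|K|$ for the number of cells of $K$. The word "bounded", the notation $O(\cdot)$ and the letter $C$ refer to constants depending only on the dimension and the degree bound of the input. They never depend on $n$ or $k$.

The complexes that we glue from polytopes become simplicial after two barycentric subdivisions. This changes size and degree by bounded factors. We use two elementary facts.

**(F1)** Suppose two bounded-degree cell structures on $K$ have a common subdivision with boundedly many simplices in each cell. Then they are the ends of a bounded-degree cell structure on $K\times I$ of size $O(|K|)$. To join either structure to the common subdivision, cone the prisms $\sigma\times I$ in order of dimension.

**(F2)** A polygon of length $\ell$ bounds a disc of bounded degree and size $O(\ell)$. Use concentric polygons whose lengths halve.

The following lemma is due to Gromov [Gr]; see also [MW, §2.1].

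**Lemma 1.**

(a) A triangulated 2-sphere of bounded degree with $v$ vertices bounds a triangulated ball of bounded degree and size $O(v)$.

(b) A compact 3-manifold with $n$ tetrahedra has a simplicial triangulation of universally bounded degree and size $O(n)$.

*Proof.* (a) Fix $A\ge1000$ exceeding all valences. Suppose the current sphere has $v$ vertices, with $v$ large, and valences at most $2A+4$. Draw it in the plane with straight edges. As in Kirkpatrick's point-location hierarchy, delete at least $v/24-3$ pairwise non-adjacent interior vertices of valence at most $11$, and triangulate the holes by diagonals. Valences grow by a factor of at most $9$.

Replace each vertex of valence $a>A$ by a path of $\lceil a/A\rceil$ vertices, each receiving at most $A$ consecutive edges. Cone off every face that is no longer a triangle. This adds at most $18v/A$ vertices and restores the valence bound. The new sphere has at most $0.99v$ vertices, and (F1) joins it to the old one by a collar of size $O(v)$. Iterate, and cone off the last sphere.

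(b) Make the triangulation simplicial and take its dual cell structure, including the dual cells in the boundary. This has bounded degree and $O(n)$ incidences. Fill the 2-cells using (F2) and the 3-cells using (a). ∎

## 3. Folding the cone into a product of trees

Let $T_k$ be the rooted tree of finite words in $\{0,\dots,k-1\}$, ordered by the prefix relation. A product of $r$ such trees is a cube complex, and we order its vertices coordinatewise. Each cube $q$ has a largest vertex $q^+$, and each vertex is $q^+$ for at most $2^r$ cubes.

An *ideal* is a finite nonempty full subcomplex whose vertex set is closed downwards. It is contractible, by moving one coordinate at a time to the root. Its *height* is the largest total word length of a vertex.

A *weight* on an ideal is a non-increasing function $w\ge1$ on its vertices. An integral chain $c$ is *dominated* by $w$ if $|c(q)|\le w(q^+)$ for every cube $q$.

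**Proposition 2.** Let $M$ be a closed triangulated PL $d$-manifold of bounded degree with $n$ top simplices. Let $2\le k\le n$ and $h=\log_k n$. There are

- a cube complex $M'$ of bounded degree and size $O(nh^d)$,
- an ideal $Y\subset T_k^{d+1}$ of height $O(h)$, with a weight $w$,
- a map $F:M'\to Y$ taking cubes isomorphically to cubes,

with the following properties.

1. There is a PL homeomorphism $M\to M'$ taking simplices to subcomplexes. Moreover, $M$ and $M'$ are the ends of a bounded-degree cell structure on $M\times I$ of size $O(nh^{d+1})$.
2. Each vertex of $Y$ has $O(k^{d+1})$ preimages.
3. $\sum_y w(y)^{3/2}=O(nh^d)$. In particular, $|Y|=O(nh^d)$.
4. If $M$ is oriented, then $F_*[M']=\partial c$ for a chain $c$ dominated by $w$.

*Proof.* **The construction.** After one barycentric subdivision, each top simplex $\sigma$ has one vertex $\sigma_i$ of each colour $i=0,\dots,d$. This changes $n$ and $h$ by bounded factors. Let $D$ bound the number of top simplices meeting a given one, including itself.

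Let $Q_\sigma$ be the orthant of nonnegative functions on the vertices of $M$ that are supported in $\sigma$. Then $Q=\bigcup Q_\sigma$ is the infinite cone on $M$. Divide it into unit cubes. It has bounded degree away from the apex. Its top cubes are
$$(\sigma,t)=\prod_i[t_i,t_i+1]\subset Q_\sigma,\qquad t\in\mathbb Z_{\ge0}^{d+1}.$$
We call $t$ the *level* and write $|t|=\sum t_i$.

Give each vertex $v$ of $M$ an infinite word consisting of $0$ followed by independent uniformly random letters. This defines a ray $\lambda_v:[0,\infty)\to T_k$. Define $F:Q\to T_k^{d+1}$ on $Q_\sigma$ by
$$F(x)=\bigl(\lambda_{\sigma_i}(x(\sigma_i))\bigr)_{i=0}^d.$$
The image of $(\sigma,t)$ is determined by the first $t_i$ random letters of each $\sigma_i$. It is uniformly distributed among $k^{|t|}$ cubes, which we also say have level $t$.

Call $(\sigma,t)$ *crowded* if $t=0$ or if more than $D$ top cubes share its image. Let $R$ be the union of the crowded cubes, let $M'$ be the frontier of $R$ in $Q$, and put $Y=F(R)$. If $(\sigma,t)$ is crowded and $t'\le t$, then $(\sigma,t')$ is crowded.

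Let $N_{\sigma,t}$ count the top simplices $\tau$ disjoint from $\sigma$ with $F(\tau,t)=F(\sigma,t)$. By independence,
$$\mathbb E N_{\sigma,t}\le nk^{-|t|}=k^{h-|t|}.\tag{1}$$
A crowded cube with $t\ne0$ has $N_{\sigma,t}\ge1$. Hence the probability that some crowded cube has $|t|=s>0$ is at most $n^2(s+1)^dk^{-s}$. For a suitable constant $A$, it follows that with probability at least $2/3$ all crowded cubes have $|t|\le Ah$.

**Properties 1 and 2.** Assume this height bound. Then $Y$ is an ideal of height $O(h)$.

If $t$ is supported on the colours of $\sigma\cap\tau$, the cubes $(\sigma,t)$ and $(\tau,t)$ have the same image. Therefore $R\cap Q_\sigma$ is exactly the union of the boxes $\prod[0,t_i+1]$ over the crowded $(\sigma,t)$. Every ray from the apex thus meets $M'$ exactly once. Pseudo-radial projection [RS, Chapter 2] gives the homeomorphism in property 1.

Each $d$-cube of $M'$ separates a crowded $(\sigma,t)$ from an uncrowded $(\sigma,t+e_i)$. It is determined by $\sigma$, $i$ and the coordinates of $t$ other than $t_i$. Thus $|M'|=O(nh^d)$. For the collar, halve all cubes of $R$ in each direction, remove $\{\max_v x(v)<1/2\}$, and apply (F1) at both ends.

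Every vertex of $M'$ lies in an uncrowded top cube. A vertex of $T_k^{d+1}$ lies in at most $(k+1)^{d+1}$ top cubes, and each is the image of at most $D$ uncrowded cubes. This proves property 2.

**Cancellation.** Expectations below are not conditioned on the height bound. If $M$ is unoriented, put $c=0$. Otherwise let $\epsilon_\sigma=\pm1$ compare the colour order of $\sigma$ with the orientation. Simplices sharing a facet have opposite signs. For a cube $q$ of level $t$, put
$$a(q)=\sum_{\sigma:\,F(\sigma,t)=q}\epsilon_\sigma.$$
Let $c=F_*[R]$, so that $\partial c=F_*[M']$. Then $c(q)=a(q)$ if the cubes over $q$ are crowded, and $c(q)=0$ otherwise.

With $p_i=k^{-t_i}$, we have
$$\mathbb E\sum_{q\text{ of level }t}a(q)^2=\sum_{\sigma,\tau}\epsilon_\sigma\epsilon_\tau\prod_{i=0}^d\bigl(p_i+(1-p_i)\mathbf 1[\sigma_i=\tau_i]\bigr).$$
Expand the product. A term omitting the indicator of colour $j$ sums to zero. Indeed, replacing $\tau$ by its neighbour across the facet opposite $\tau_j$ is a sign-reversing involution that preserves all other vertices. The expectation is therefore $n\prod(1-p_i)\le n$.

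For $t\ne0$, the number of cubes sharing the image of a crowded $(\sigma,t)$ is at most $D+N_{\sigma,t}\le(D+1)N_{\sigma,t}$. Hence the sum of $c(q)^2$ at level $t$ is at most $(D+1)\sum_\sigma N_{\sigma,t}$. Combining the two estimates with (1),
$$\mathbb E\sum_{q\text{ of level }t}c(q)^2\le Cn\min(1,k^{h-|t|}).\tag{2}$$

**The weight.** For a top cube $q$, let $c^*(q)=\max\{|c(p)|:p^+\ge q^+\}$. Suppose $q$ has level $t$, and put $s=|t|$. Tree automorphisms preserving the distribution permute the $k^s$ cubes of level $t$ transitively. Bounding a maximum of squares by their sum and using (2), we get
$$\mathbb E\,c^*(q)^2\le Ck^{h-s}\sum_{t'\ge t}\min(1,k^{h-|t'|})\le
\begin{cases}Ck^{h-s}(1+h-s)^{d+1},&s\le h,\\ Ck^{2(h-s)},&s>h.\end{cases}$$

Let $Z_t$ be the sum of $1+c^*(q)^{3/2}$ over the top cubes $q\subset Y$ of level $t$. For $s\le h$, Jensen's inequality gives
$$\mathbb EZ_t\le Cn\,k^{-(h-s)/4}(1+h-s)^{d+1}.$$
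For $s>h$, count the cubes using (1), and note that $(c^*)^{3/2}\le(c^*)^2$ because $c^*$ is an integer. This gives $\mathbb EZ_t\le Cn\,k^{h-s}$.

There are at most $(s+1)^d$ levels with $|t|=s$. Hence $\mathbb E\sum_tZ_t=O(nh^d)$, uniformly in $k\ge2$. By Markov's inequality, some choice of words satisfies both the height bound and $\sum_tZ_t=O(nh^d)$. Fix such a choice.

For a vertex $y\in Y$, replace its empty coordinates by the word $0$. The result is $q^+$ for a top cube $q\subset Y$, and the map $y\mapsto q$ is at most $2^{d+1}$-to-one. The weight $w(y)=1+c^*(q)$ has properties 3 and 4. ∎

## 4. Spreading out multiplicities

Let $Y$ be an ideal in $T_k^r$, with $r$ bounded, and let $w$ be a weight. Let $Y[w]\subset T_2\times T_k^r$ be the ideal with vertices $(u,y)$, where $y\in Y$ and $2^{|u|}\le w(y)$. Here $|u|$ is the length of $u$. We identify $Y$ with $\{\varnothing\}\times Y$.

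We have $|Y[w]|=O(\sum_y w(y))$. The height of $Y[w]$ exceeds that of $Y$ by at most $\log_2\max w$.

**Lemma 3.** If $c$ is dominated by $w$, there is an integral chain $\hat c$ on $Y[w]$ with
$$\partial\hat c=\partial c,\qquad \|\hat c\|_\infty\le\|\partial c\|_\infty+r(k+1),\qquad \|\hat c\|_1=O\Bigl(\sum_yw(y)^{3/2}\Bigr).$$

*Proof.* Let $c_j$ be obtained from $2^{-j}c$ by rounding every coefficient towards zero. For $u\ne\varnothing$, let $e_u$ be the edge from the parent of $u$ to $u$. Put
$$\hat c=c+\partial\sum_{u\ne\varnothing}e_u\times c_{|u|}
=\sum_u u\times(c_{|u|}-2c_{|u|+1})-\sum_{u\ne\varnothing}e_u\times\partial c_{|u|}.$$
If $c_j(q)\ne0$, then $2^j\le w(q^+)$, so $\hat c$ lies in $Y[w]$. Clearly $\partial\hat c=\partial c$.

The coefficients of $c_j-2c_{j+1}$ lie in $\{0,\pm1\}$. Each cube is a facet of at most $r(k+1)$ cubes, so
$$\|\partial c_j\|_\infty\le2^{-j}\|\partial c\|_\infty+r(k+1).$$
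Finally, $\|\hat c\|_1\le C\sum_j2^j\|c_j\|_1$. A cube with $|c(q)|=x\ge1$ contributes at most $x(1+\log_2x)\le2x^{3/2}$ to this last sum. ∎

The *canonical path* of a vertex of $Y$ shortens the first coordinate to the empty word, then the second, and so on. These paths form a spanning tree of $Y$.

**Lemma 4.** Let $k=2$, let $Y$ have height $H$, and let $A\ge1$ be bounded. There is a weight $w$ with $\sum w=O((H+1)|Y|)$ such that every reduced integral cycle $z$ on $Y$ with $\|z\|_\infty\le A$ bounds a chain on $Y[w]$ with bounded coefficients.

*Proof.* Let $w_0(y)$ count the vertices whose canonical path contains $y$. Then $\sum w_0\le(H+1)|Y|$.

To see that $w_0$ is a weight, let $i$ be the first nonempty coordinate of $y$. Shortening $y_i$ moves along every canonical path through $y$, so it does not decrease $w_0$. If we shorten $y_l$ with $l>i$, then shortening coordinate $l$ of the starting vertex injects the paths counted at $y$ into those counted at the new vertex.

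On chains of $T_2$, let $\kappa$ send each vertex to the path joining the root to it, and let $\pi$ send each vertex to the root. Both vanish on edges. Then $\partial\kappa+\kappa\partial=1-\pi$. Hence
$$K=\sum_i\pi^{\otimes(i-1)}\otimes\kappa\otimes1^{\otimes(r-i)}$$
satisfies $\partial Kz=z$. If $q$ occurs in $Kp$, it occurs once, and $q^+$ lies on the canonical path of $p^+$. Thus $Kz$ is dominated by $w=2^rAw_0$. Apply Lemma 3. ∎

## 5. Proof of Theorem B

We treat orientations, spin structures and smoothings as *structures* on PL manifolds, that is, as lifts of the stable tangent microbundle. For smoothings this is justified by [HM]. We use two classical facts; see [MM, St].

- A compact PL manifold has finitely many structures of each of our kinds, up to equivalence. This holds because the relevant fibres over $BPL$ have finite homotopy groups.
- The bordism groups $\Omega_j$ are finitely generated. They are finite in the unoriented cases, and whenever $4\nmid j$.

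Take $k=2$. A map $f:N\to Y$ from a simplicial complex to an ideal is *controlled* if $N$ has bounded degree, $f$ has bounded Lipschitz constant on each simplex, and each cube of $Y$ meets the images of boundedly many simplices. Then $|N|=O(|Y|)$. A *controlled bordism* is a bordism of manifolds with structure, equipped with a controlled map.

**Proposition 5.** In the situation of Theorem B, the map $F:M'\to Y$ has a controlled null-bordism over a larger ideal of size $O(n\log^en)$.

*Proof.* The map $F$ is controlled by Proposition 2(2), and it lands in the cubical skeleton $Y^{(d)}$. We descend through $j=d,\dots,0$. Suppose we have reached, by controlled bordisms, a controlled map $f:N\to Y^{(j)}$. We will enlarge $Y$ if necessary and reach a map into $Y^{(j-1)}$. After the step $j=0$, the manifold is empty.

**The obstruction cycle.** Subdivide $N$ a bounded number of times, and apply simplicial approximation and (F1). We may then assume that $f$ is simplicial into the barycentric subdivision of $Y^{(j)}$.

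In each $j$-cube $q$, choose a standard small $j$-simplex $\delta_q$ inside an open simplex of this subdivision. A simplicial map is a product over such a set, so
$$f^{-1}(\delta_q)\cong V_q\times\delta_q,$$
where $V_q$ is a closed $(d-j)$-manifold with structure. After a further bounded subdivision, these preimages are subcomplexes. Together with their maps and structures, they belong to a finite list independent of $n$.

The chain $z=\sum[V_q]\,q$ is the image of $[N,f]$ under
$$\Omega_d(Y^{(j)})\longrightarrow\Omega_d(Y^{(j)},Y^{(j-1)})=C_j(Y;\Omega_{d-j}).$$
It is therefore a cycle. For $j=0$ it is a reduced cycle, because $N$ is null-bordant. Its coefficients are *bounded*, meaning that they lie in a finite set independent of $n$.

**A bounded filling.** We find a chain $b$ with bounded coefficients and $\partial b=z$.

- If $\Omega_{d-j}$ is finite, use the contractibility of $Y$.
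- If $j=d$ and $\Omega_0=\mathbb Z$, then $z=F_*[M']$. Use Proposition 2(3),(4) and Lemma 3. The enlarged ideal still has size $O(n\log^dn)$.
- There are at most $\lfloor d/4\rfloor$ other steps. In each, split $\Omega_{d-j}$ into cyclic groups. Use contractibility for the finite summands and Lemma 4 for the infinite ones. This multiplies $|Y|$ by $O(\log n)$.

The height remains $O(\log n)$ throughout.

**Descent.** Fix a triangulated manifold $L_a$ representing each possible coefficient $a$ of $b$. For each $(j+1)$-cube $p$, add $L_{b(p)}\times p$ to the bordism, mapped by projection. With the appropriate sign, this changes $z$ to $z-\partial b=0$. We may therefore assume that every $V_q$ bounds a manifold $U_q$ with structure.

For each member of the finite list, choose once and for all such a $U_q$, and a triangulation of $U_q\times\delta_q$ extending that of $V_q\times\delta_q$. Attach these products to $N\times I$ along the disjoint sets $f^{-1}(\delta_q)\times\{1\}$, and map them by projection to $\delta_q$.

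This is a controlled bordism. Its new end misses the interior of every $\delta_q$. Radial projection in each cube gives a controlled homotopy of that end into $Y^{(j-1)}$.

There are only $d+1$ steps, so all constants remain bounded. ∎

Theorem B follows because $M'\cong M$. To extend the given triangulation, attach the collar of Proposition 2(1) and use (F1). ∎

## 6. Proof of Theorem A

### 6.1 A chain complex of singularity types

We use a rigid version of the usual encoding of coloured triangulations by graphs. A *$j$-gem* consists of a finite linearly ordered set $X^+$, a finite set $X^-$, and a sequence of bijections
$$\mu_0,\dots,\mu_j:X^+\to X^-.$$
Its *size* is $|X^+|$. Its *components* are those of the associated bipartite graph, with the induced orders.

An isomorphism of gems is a pair of bijections that commutes with each $\mu_i$ and preserves the order of $X^+$. Thus **there is at most one isomorphism between two gems**. There are at most $(s!)^j$ isomorphism types of size $s$.

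A gem encodes a closed oriented pseudomanifold: take a $j$-simplex for each element of $X^+\sqcup X^-$, and glue $x$ to $\mu_i x$ along the facet opposite vertex $i$. Let $\partial_i$ delete $\mu_i$. The components of $\partial_i\gamma$ encode the links of the vertices of colour $i$.

Let $\mathcal C_j$ be the free abelian group on the types of connected $j$-gems. Identify any gem with the sum of its components. Then $\partial=\sum(-1)^i\partial_i$ makes $\mathcal C_*$ a chain complex. Put
$$\Bigl\|\sum a_\gamma\gamma\Bigr\|=\sum|a_\gamma|\operatorname{size}(\gamma).$$
The *width* of a chain is the largest size of a connected gem occurring in it.

**Lemma 6.** There are linear maps $P:\mathcal C_j\otimes\mathbb Q\to\mathcal C_{j+1}\otimes\mathbb Q$ that do not increase width, have norm bounded in terms of $j$, and satisfy $\partial P+P\partial=1$ for $j\ge1$.

*Proof.* Recall the chain homotopy for barycentric subdivision. For a face $S$ of the ordered simplex $\{0,\dots,j\}$, let $b_S$ be a formal barycentre, with $b_{\{i\}}=i$. Let $b_S\cdot$ denote prefixing by $b_S$. Put $\operatorname{sd}[i]=[i]$ and $P_0[i]=0$, and define recursively
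$$\operatorname{sd}[S]=b_S\cdot\operatorname{sd}\partial[S],\qquad P_0[S]=b_S\cdot([S]-P_0\partial[S]).$$
Then $\partial P_0+P_0\partial=1-\operatorname{sd}$.

Given a $j$-gem $\gamma$, choose independent random bijections $\nu_S:X^+\to X^-$. Here $\nu_S$ is uniform among the bijections preserving every component of $(\mu_i)_{i\in S}$. In particular, $\nu_{\{i\}}=\mu_i$.

Substitute $\nu_S$ for $b_S$ in $P_0[0,\dots,j]$ and in $\operatorname{sd}[0,\dots,j]$, and take expectations. Call the resulting rational chains $P\gamma$ and $\Phi\gamma$.

These definitions are additive over the components of $\gamma$. The $\nu_S$ with $i\notin S$ have exactly the law used for $\partial_i\gamma$. Consequently
$$\partial P+P\partial=1-\Phi.$$
The norm bound is immediate. The width bound holds because each $\nu_S$ preserves the components of $\gamma$.

It remains to show that $\Phi=0$ for $j\ge1$. Up to an overall sign,
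$$\Phi\gamma=\sum_\pi\operatorname{sgn}(\pi)\,\mathbb E\bigl(\nu_{\pi\{0,\dots,j\}},\dots,\nu_{\pi\{0,1\}},\mu_{\pi(0)}\bigr),$$
where $\pi$ ranges over the permutations of $\{0,\dots,j\}$.

Fix $\pi$ and let $g=\mu_{\pi(1)}\mu_{\pi(0)}^{-1}$, a permutation of $X^-$. Composing all entries with $g$ does not change the type of a gem, since $X^-$ is unordered. It replaces the last entry by $\mu_{\pi(1)}$. It preserves the joint law of the other entries, because $g$ preserves the components of $(\mu_i)_{i\in S}$ whenever $S\supset\pi\{0,1\}$. Hence the terms for $\pi$ and $\pi\circ(0\,1)$ cancel. ∎

### 6.2 A small singular filling

We may assume that $M$ is connected. By Lemma 1, we may also assume that it has universally bounded degree. Let $n$ be its number of tetrahedra, which we may take to be large. Apply Proposition 2 and Lemma 3 with
$$k=\lfloor(\log n)^{1/10}\rfloor,\qquad h=\log_kn=O(\log n/\log\log n).$$
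We obtain a 4-chain $\hat c$ in $T_2\times T_k^4$ with
$$\partial\hat c=F_*[M'],\qquad\|\hat c\|_1=O(nh^3),\qquad\|\hat c\|_\infty=O(k^4).$$

Take $|\hat c(q)|$ copies of each 4-cube $q$, oriented by the sign of $\hat c(q)$. Also take the cone on $M'$, divided into pyramids and oriented to have boundary $-M'$.

Over each 3-cube, the signed count of cube facets and pyramid bases is zero. Pair them with opposite signs, and glue each pair by the identity of that 3-cube. The simplices of the barycentric subdivision, with vertices coloured by the dimensions of the faces, form a 4-gem $\alpha$. Order its positive elements arbitrarily. We have $\|\alpha\|=O(nh^3)$.

One component of $\partial_0\alpha$ is the link of the apex. This is a gem $\gamma$ encoding the barycentric subdivision of $M'$.

For any other component of any $\partial_i\alpha$, all the polytopes involved have a vertex over one fixed vertex of $T_2\times T_k^4$. Such a vertex lies in $O(k^4)$ 4-cubes, each taken $O(k^4)$ times. By Proposition 2(2), it lies under $O(k^4)$ pyramids. Therefore
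$$\partial\alpha=\gamma-z,\qquad\|z\|=O(nh^3),\qquad\operatorname{width}(z)\le m,$$
where $m=O(k^8)=O((\log n)^{4/5})$. In particular, $m!=n^{o(1)}$.

Since $M'$ has bounded degree, all components of the gems $\partial_i\gamma$ have size at most a universal constant $D_1$. Call a connected gem *small* if its size is at most $D_1$, and *large* otherwise. The chain $\partial z=\partial\gamma$ involves only small gems.

By Lemma 6, $z=\partial Pz+P\partial z$. Round the coefficients of $Pz$ and $P\partial z$ towards zero, obtaining integral chains $\eta$ and $\beta$. The remainder is
$$\rho=z-\partial\eta-\beta=\partial(Pz-\eta)+(P\partial z-\beta).$$
Each type of size at most $m$ contributes a rounding error of less than one, so
$$\|\rho\|\le6m^2(m!)^4=n^{o(1)}.$$
Putting $\theta=\alpha+\eta$, we have
$$\partial\theta=\gamma-\beta-\rho,\qquad\|\theta\|=O(nh^3).\tag{3}$$
Only small gems occur in $\beta$. The gem $\gamma$ has size greater than $m$, so it occurs in neither $\beta$ nor $\rho$.

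### 6.3 Realizing the identity by a manifold

A connected 1-gem $\omega$ encodes a polygon. For each type $\omega$, fix a disc $\Delta_\omega$ filling this polygon as in (F2).

For a finite set $S$, let $\Pi(S)$ be the permutohedron obtained by truncating the faces of the simplex on $S$. It has one facet $\Pi(A)\times\Pi(S\setminus A)$ for each nonempty proper subset $A\subset S$.

Given a gem $\delta$ with colour set $S$, where $3\le|S|\le5$, construct $B(\delta)$ as follows.

1. Take a copy of $\Pi(S)$ for each element of $X^+\sqcup X^-$.
2. Glue the copies $x$ and $\mu_ix$ along the facet $A=S\setminus\{i\}$.
3. The facets $A=S\setminus\{a,b\}$ now form products of $\Pi(A)$ with the polygons $\omega$ of $(\mu_a,\mu_b)$. Attach $\Pi(A)\times\Delta_\omega$ to each, using the unique identification of $\omega$ with its type.

Topologically, $B(\delta)$ is the pseudomanifold of $\delta$ with an open regular neighbourhood of its codimension-three skeleton removed. It is a compact oriented PL manifold of universally bounded degree and size $O(\|\delta\|)$. Its boundary has the following form.

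- For a 2-gem, the boundary is empty.
- For a 3-gem, it consists of the surfaces $B(\partial_i\delta)$.
- For a 4-gem, it consists of disjoint *vertex pieces* $B(\delta')$, one for each component $\delta'$ of each $\partial_i\delta$, joined by *edge pieces* $I\times B(\delta'')$, where $\delta''$ is a connected 2-gem. A vertex piece of colour $i$ has orientation sign $(-1)^i$, up to one overall convention.

Take copies of $B(\delta)$ according to the signed coefficients of $\theta$. Glue vertex pieces of equal type and opposite sign in pairs, using the unique isomorphisms, until only the terms of $\partial\theta$ remain. The result is an oriented 4-manifold of bounded degree and size $O(nh^3)$.

The edge pieces join end to end. All identifications are induced by isomorphisms of gems, which are unique, so there is no monodromy. The edge pieces therefore form products $J\times B(\delta'')$, where $J$ is an arc or a circle. Treat each product as follows.

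- If $\delta''$ is small, attach $J\times H$, where $H$ is a fixed handlebody bounded by $B(\delta'')$. For a sphere, $H$ is a ball.
- If $\delta''$ is large and $J$ is a circle, attach $\Delta\times B(\delta'')$, where $\Delta$ fills $J$ as in (F2).
- If $\delta''$ is large and $J$ is an arc, close $J$ with one new edge and fill the resulting polygon by a disc $\Delta$ as in (F2). Attach $\Delta\times B(\delta'')$ along $J\times B(\delta'')$. In the boundary, this replaces $J$ by a single edge.

Each attachment costs a bounded multiple of the size of the product being treated. The degree remains bounded.

By (3), the boundary now has three parts.

1. The piece $B(\gamma)$, with its boundary spheres capped by balls. This is $M$.
2. Small vertex pieces capped by handlebodies. These are closed oriented 3-manifolds from a fixed finite list. Fill each with a fixed oriented 4-manifold, using Rokhlin's theorem $\Omega_3^{SO}=0$.
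3. The other large vertex pieces, together with their caps and the products of length one joining them. These vertex pieces all come from $\rho$. This part is thus a closed oriented 3-manifold of bounded degree and size $O(\|\rho\|)=n^{o(1)}$.

Subdivide so that everything is simplicial. By the last sentence of Theorem B, the third part has a bounded-degree filling of size $n^{o(1)}$ extending its triangulation. Attach this filling.

We obtain an oriented 4-manifold with boundary $M$, universally bounded degree, and size
$$O(nh^3)=O\bigl(n(\log n/\log\log n)^3\bigr).\qquad∎$$

## 7. Simply connected fillings and shadows

We use boundary-decorated shadows as in [CT, §3].

**Proposition 7.** Let $M$ be a closed connected spin 3-manifold with a bounded-degree triangulation by $n$ tetrahedra. Let $L$ be a possibly empty link in its 1-skeleton. Then $M$ spin-bounds a simply connected 4-manifold of bounded degree and size $O(n\log^3n)$. Moreover, the exterior of $L$ has a shadow with $O(n\log^3n)$ vertices.

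*Proof.* Proposition 5 gives a spin filling $W$ and a controlled map $g:W\to Y$, with $|Y|=O(n\log^3n)$. Discard the closed components of $W$. By Proposition 2(1), $L$ is a subcomplex of $\partial W=M$.

**A handlebody and a graph.** After adding an external collar, $W$ has a handle decomposition with one $i$-handle for each $i$-simplex. Let $X_0$ be the union of the handles of index at most two. The attaching spheres of the 3-handles cut $\partial X_0$ into regions. There is a punctured 3-sphere for each 4-simplex, and one punctured copy of $M$, which contains $L$.

Let $\Gamma_0$ be the dual graph of $\partial W$, placed in the punctured $M$. Extend it to a connected graph $\Gamma_1\subset\partial X_0$ by adding a vertex in each other region and an edge crossing each attaching sphere.

For every vertex $s$ of $\Gamma_1$, choose a vertex $y_s\in Y$ at bounded distance from the image under $g$ of the corresponding simplex. Enlarge $X_0$ to an oriented handlebody $X_1$ by adding

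- a 0-handle for each vertex of $Y$,
- a 1-handle for each edge of $Y$,
- a 1-handle from a point near $s$ to $y_s$, for each $s$.

Extend the spin structure over these handles. Let $\Gamma\subset\partial X_1$ consist of $\Gamma_1$, the graph $Y^{(1)}$, and the *connecting edges* $sy_s$. Each edge of $\Gamma$ outside $\Gamma_0$ crosses its own sphere exactly once. For the new edges, this is the belt sphere of the 1-handle.

Because $g$ is controlled, $\Gamma$ has bounded degree. For the same reason, each edge $ss'$ of $\Gamma_1$ lies in a cycle of bounded length consisting of that edge, two connecting edges, and a path in $Y$. Fix such a cycle and call it the *rectangle* of $ss'$.

**Ordering the edges.** Choose a forest in $\Gamma_1$ joining every vertex to $\Gamma_0$. Add one connecting edge $s_0y_{s_0}$ and the spanning tree of canonical paths in $Y$. Together these form a spanning tree of $\Gamma/\Gamma_0$. Order the remaining edges outside $\Gamma_0$ as follows.

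1. Take the edges of $Y$ by increasing total word length of the top vertex $y$. Each shortens a coordinate of $y$ later than the first nonempty one. Those two coordinates span a square whose other sides are two tree edges and a lower edge.
2. Take the connecting edges $sy_s$ by increasing distance from $s$ to $s_0$ in the union of $\Gamma_0$ and the forest. Each completes a rectangle.
3. Take the remaining edges of $\Gamma_1$. Each completes its own rectangle.

We obtain edges with spheres $S_1,\dots,S_p$, and cycles $\ell_1,\dots,\ell_p$ of bounded length. The cycle $\ell_i$ meets $S_i$ once and misses $S_j$ for $j>i$. Perturb the cycles to disjoint knots missing $L$. Attach a 2-handle along each, choosing the parity of its framing so that the spin structure extends.

**The boundary.** The sphere $S_p$ meets only $\ell_p$. A regular neighbourhood of $S_p\cup\ell_p$ is a punctured $S^1\times S^2$, and the surgery turns it into a ball. Thus the surgery has the same effect as cutting along $S_p$ and capping with balls. The identification is the identity outside a ball that misses $L$ and the other knots.

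Repeat this for $p-1,\dots,1$. What remains is a connected sum of $M$ with 3-spheres, arranged along a tree. Hence the new boundary is $M$, with its original link and spin structure.

**The fundamental group.** The map $\pi_1\Gamma\to\pi_1\partial X_1$ is onto, by the description of the regions. The map $\pi_1\partial X_1\to\pi_1X_1$ is onto, because all handles have index at most two.

Along the rectangle of every edge of $\Gamma_0$, attach one more 2-handle over which the spin structure extends, together with a 2-handle along a 0-framed meridian. Such a pair changes neither the boundary nor its spin structure. Call the result $X$.

By the ordering above, every loop of $\Gamma$ is homotopic in $X$ into $\Gamma_0$. The last rectangles then move it into $Y^{(1)}$, whose loops are killed by the squares of step 1. Thus $X$ is simply connected.

**Complexity.** All added attaching curves have bounded length, and boundedly many pass along any edge of $\Gamma$. We may place $\Gamma$ and $L$ off the original 2-handles using finitely many local models, and take the added curves in a thin neighbourhood of $\Gamma$.

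Thus $X$ is obtained by attaching 2-handles to a 1-handlebody with $O(n\log^3n)$ handles. The attaching link together with $L$ runs over each 1-handle in boundedly many strands. It meets each 0-handle in a tangle from a fixed finite list, with framings recorded for the attaching curves.

Triangulate these finitely many models, using standard triangulations on the feet of the 1-handles, so that the attaching solid tori are subcomplexes. These framed solid tori again belong to a finite list, so we can extend over the 2-handles by fixed triangulations. This gives bounded degree and size $O(n\log^3n)$.

Finally, write the 1-handlebody as $\Sigma\times D^2$, where $\Sigma$ has one disc for each 0-handle and one band for each 1-handle. The attaching link together with $L$ has a diagram on $\Sigma$ with boundedly many crossings in each disc and band. By [CT, §3.2], the mapping cylinder of the projection is a shadow with one vertex per crossing. Cap the attaching curves by discs, mark $\partial\Sigma$ false, and mark $L$ external. This is the required shadow. ∎

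Theorem C follows from Proposition 7 and Lemma 1.

**Proof of Theorem D.** We use geometrization and the following results of [CT].

- Dehn filling does not increase shadow complexity (§3.3).
- $\operatorname{sc}(M)$ is at most the sum of the shadow complexities of the hyperbolic pieces of $M$ (§§3.3–3.4 and the proof of Theorem 5.5).
- A hyperbolic 3-manifold of finite volume $V$ contains a link whose complement has a partially ideal triangulation with $O(V)$ tetrahedra (Theorem 5.4, due to W. Thurston).

The Gromov norm is the total volume of the hyperbolic pieces divided by a universal constant. The function $x\log^3(2+x)$ is superadditive, and hyperbolic volumes are bounded below. It therefore suffices to show that a compact connected oriented 3-manifold $E$ with empty or toral boundary and $n$ tetrahedra has $\operatorname{sc}(E)=O(n\log^3(2+n))$.

By Lemma 1(b), assume that $E$ has bounded degree. On each boundary torus, choose two simple edge cycles $\mu,\lambda$ forming a homology basis. To find them, take a spanning tree and a disjoint dual spanning tree, and use the fundamental cycles of the two remaining edges.

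Attach a disc along $\mu$ by (F2), and then a ball by Lemma 1(a). This produces a closed oriented manifold of bounded degree and size $O(n)$. Each $\lambda$ is isotopic to the core of its solid torus, so the link formed by the curves $\lambda$ has exterior $E$. Choose any spin structure and apply Proposition 7. ∎
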